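\documentclass{article}

\usepackage{a4}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defin}[theo]{Definition}
\newtheorem{question}[theo]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\TT}{\mathcal T}
\newcommand{\hh}{\mathfrak h}
\newcommand{\Td}{\mathrm{Td}}

\newenvironment{proof}{{\flushleft \em Proof : }}{\hfill $\square$ \vspace{5mm}}

\begin{document}

\title{Rank rigidity for nonpositively curved manifolds with full limit set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Hadamard manifolds in which every geodesic has rank at least two, for
instance because it bounds a flat strip. We prove that such a manifold is a
product or a symmetric space as soon as the limit set of its isometry group is
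the whole sphere at infinity. This is the Riemannian case of the higher rank
rigidity conjecture of Ballmann and Buyalo. No recurrence of the geodesic flow
is assumed.

The result is local at infinity: it is enough that the limit set contain an
open set in which only geodesics of higher rank end.

Finally, we obtain rank rigidity without any isometry for Einstein metrics, and
for analytic metrics whose Tits boundary has smaller dimension than the sphere
at infinity.
\end{abstract}

\section{Introduction}

Flat strips are exceptional on a nonpositively curved manifold of finite volume,
unless its universal cover is a product or a symmetric space. This is the
content of the rank rigidity theorem of W. Ballmann \cite{Ba1} and of K. Burns
and R. Spatzier \cite{BS}, which builds on \cite{BBE}, \cite{BBS}. In the form
given by P. Eberlein and J. Heber \cite{EH}, it asks that the isometry group
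satisfy the \emph{duality condition}: modulo this group, every tangent vector is
nonwandering under the geodesic flow.

\medskip

In infinite volume the nonwandering set can be small. Y. Coud\`ene and
B. Schapira \cite{CS} studied the geodesic flow in that generality. They showed
that ergodicity is generic among the invariant probability measures carried by
the nonwandering vectors that bound no flat strip, provided these vectors form
an open subset of the nonwandering set and include three periodic orbits. A more
basic question precedes this one: which manifolds have no vector at all outside
the flat strips?

\medskip

W. Ballmann and S. Buyalo \cite{BBu} conjectured that recurrence is irrelevant
here, and that only the size of the limit set matters. Their conjecture (see
also the introduction of \cite{St1}) concerns a locally compact, geodesically
complete CAT(0) space $X$ with a group of isometries whose limit set is all of
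$\partial X$. It predicts that if the Tits boundary has diameter $\pi$, that is,
if every geodesic bounds a flat half-plane, then $X$ is a product, a symmetric
space or a Euclidean building. For manifolds, this was known under the duality
condition \cite{EH} and, by an algebraic study of J. Heber \cite{He}, for
homogeneous spaces. The results of \cite{BBr}, \cite{CaS}, \cite{St1},
\cite{St2} on singular spaces assume a cocompact action or a periodic flat.

\medskip

Our main goal is to prove this conjecture for all Hadamard manifolds, that is,
for smooth, complete, simply connected manifolds of nonpositive curvature. The
\emph{rank} of a geodesic is the dimension of its space of parallel Jacobi
fields; it is at least two if the geodesic bounds a flat strip. The \emph{limit
set} of a group of isometries is the set of accumulation points of an orbit in
$\partial X$.

\begin{theo}\label{full}
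Let $X$ be a Hadamard manifold in which every geodesic has rank at least two.
Assume that the limit set of the isometry group of $X$ is $\partial X$. Then $X$
is a nontrivial Riemannian product or a symmetric space of rank at least two.
\end{theo}

The duality condition and homogeneity both imply that the limit set is full, so
that the theorems of \cite{EH} and \cite{He} are special cases. We use neither
of them. Theorem \ref{full} follows from a statement in which both assumptions
are made only on a small part of the boundary.

\begin{theo}\label{local}
Let $X$ be a Hadamard manifold and $U$ a nonempty open subset of $\partial X$,
contained in the limit set of the isometry group. Assume that every geodesic
ending in $U$ has rank at least two. Then $X$ is a nontrivial Riemannian product
or a symmetric space of rank at least two.
\end{theo}

Applied to the group of deck transformations, this reads as follows.

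\begin{corol}
Let $M$ be a connected, complete, nonpositively curved manifold, whose universal
cover is neither a product nor a symmetric space of higher rank. Then the
endpoints of rank one geodesics are dense in the interior of the limit set of
$\pi_1(M)$. If this interior is nonempty, then $T^1M$ contains a nonempty open
set of vectors that bound no flat strip.
\end{corol}

We do not claim that these vectors are nonwandering, and we say nothing about
singular spaces.

\medskip

The isometries enter only in the last lines of the proof. For analytic metrics,
they can be replaced by a mild condition at infinity.

\begin{theo}\label{analytic}
Let $X$ be a Hadamard manifold of dimension $n$ in which every geodesic has rank
at least two. Assume that one of the following holds:
\begin{enumerate}
\item the metric is real analytic, and no open subset of the Tits boundary is
homeomorphic to $\R^{n-1}$;
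\item the metric is Einstein.
\end{enumerate}
Then $X$ is a nontrivial Riemannian product or a symmetric space of rank at
least two.
\end{theo}

The classical proofs use recurrence to show that flats are complete, that
asymptotic flats share a Weyl chamber, and that these chambers produce an
invariant of the holonomy. We study instead the Jacobi fields along one whole
flat, whose norms are convex functions. Either all nearby flats contain a
singular direction, and these directions reduce the holonomy of an open cone; or
one of them contains none, and the Tits metric is continuous on an open set.

Two ideas are borrowed from the classical theory, for which we refer to
\cite{BBE} and \cite{Ba2}, chapter IV: the reduction to Berger's holonomy
theorem, and the use of invariance of domain to join nearly antipodal points by
flats. Our proof that flats are complete is in the spirit of the completeness of
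nullity foliations \cite{Fe}. For other criteria of symmetry in terms of flats,
see \cite{EO}.

\bigskip

In section \ref{basic}, we recall some facts on Hadamard manifolds and state the
key proposition. Section \ref{flats} constructs the flats and describes their
Jacobi fields. The two cases of the key proposition are treated in sections
\ref{nosing} and \ref{sing}. The theorems are deduced in section \ref{end}.

\section{Rank, parallel sets and holonomy}\label{basic}

Let $X$ be a Hadamard manifold of dimension $n\ge2$. A \emph{line} is a complete
geodesic, and a \emph{flat} is a complete, flat, totally geodesic submanifold. A
nonzero vector $v\in T_pX$ generates a line $\gamma_v$, ending at
$v^+\in\partial X$. We write the Jacobi equation as
$J''+R(J,\dot\gamma)\dot\gamma=0$. Unless otherwise stated, the facts recalled
in this section can be found in \cite{Ba2} or \cite{BH}.

\begin{defin}
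We denote by $W(v)\subset T_pX$ the space of initial values of the parallel
Jacobi fields along $\gamma_v$. Its dimension is the \emph{rank} of $v$. The
\emph{parallel set} $P(v)$ is the union of the lines that stay at bounded
distance from $\gamma_v$.
\end{defin}

The norm of a Jacobi field is convex, and a Jacobi field bounded on $\R$ is
parallel. We will often combine this with an elementary remark: a continuous
convex function on a closed convex subset of $\R^k$, which is bounded above on a
ray, is nonincreasing along all parallel rays.

A closed convex subset $P$ of $X$ is the closure of a totally geodesic
submanifold $P^\circ$, its interior. A point of $P$ is interior if and only if
its tangent cone is a vector space, and an open segment of $P$ with one interior
endpoint lies in $P^\circ$ (\cite{CG}, section 1). The set $P(v)$ is closed and
convex, and splits as a product $\R\times C$. The vector $v$ thus extends to a
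parallel vector field on $P(v)$, the \emph{direction field}, which is a Jacobi
field along every segment of $P(v)$. The tangent cone of $P(v)$ at $p$ is
contained in $W(v)$.

\medskip

The boundary $\partial X$ is a sphere for the cone topology, which is used by
default. It also carries the Tits metric $\Td$, which is CAT(1) and invariant
under isometries. In particular, local Tits geodesics of length at most $\pi$
are minimizing. The boundary of a flat is a round sphere for $\Td$. Two rays
issued from the same point and ending at $\xi,\zeta$ are at distance at most
$t\,\Td(\xi,\zeta)$ at time $t$. Finally, if $\xi,\eta$ are the ends of
$\gamma_v$, then
\begin{equation}\label{halfplane}
\Td(\xi,\zeta)+\Td(\zeta,\eta)=\pi\quad\Longrightarrow\quad
\zeta\in\partial P(v).
\end{equation}
Indeed, the sum of the Busemann functions of $\xi$ and $\eta$ is convex, is
minimal exactly on $P(v)$, and has asymptotic slope
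$-\cos\Td(\xi,\zeta)-\cos\Td(\zeta,\eta)=0$ along the rays ending at $\zeta$.

\begin{defin}
A connected open subset of $X$ has \emph{small holonomy} if its holonomy Lie
algebra $\hh$ at some point satisfies $\hh v\ne v^\perp$ for some tangent vector
$v\ne0$.
\end{defin}

This property passes to connected open subsets. By the theorems of de Rham and
of Berger and Simons \cite{Si}, if $X$ itself has small holonomy, then it is a
nontrivial product or a symmetric space of rank at least two.

For $p\in X$ and $V\subset\partial X$, let $C(p,V)$ be the union of the open
rays from $p$ to the points of $V$. All our results rest on the following
proposition.

\begin{prop}\label{key}
Let $U\subset\partial X$ be a nonempty open set such that every line ending in
$U$ has rank at least two. Then there is a nonempty connected open set
$V\subset U$ with one of the following properties:
\begin{itemize}
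\item[(a)] for some $p\in X$, the cone $C(p,V)$ has small holonomy;
\item[(b)] every sequence of $\partial X$ that converges to a point of $V$ in
the cone topology also converges to it in the Tits metric.
\end{itemize}
\end{prop}

\section{Regular flats}\label{flats}

In sections \ref{flats} to \ref{sing}, we fix $U$ as in proposition \ref{key}.
Let $k\ge2$ be the least rank of a line ending in $U$, and $m=n-k$. A vector
$v$, or the line $\gamma_v$, is \emph{regular} if $v^+\in U$ and $v$ has rank
$k$.

\subsection{Completeness}

Let $W_T(v)$ be the space of initial values of the parallel Jacobi fields along
$\gamma_v([-T,T])$. It is the kernel of a semidefinite operator that depends
smoothly on $v$, namely the integral over $[-T,T]$ of
$R(\cdot,\dot\gamma_v)\dot\gamma_v$ in a parallel frame. If $v$ is regular and
$T$ is large, then $W_T(v)=W(v)$. For $v'$ close to $v$, we get
$k\le\dim W(v')\le\dim W_T(v')\le k$. So the regular vectors form an open set,
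over which $W$ is a smooth vector bundle.

\begin{lem}\label{complete}
If $v$ is regular, then $P(v)=\exp W(v)$ is a flat of dimension $k$, and all the
lines parallel to $\gamma_v$ are regular.
\end{lem}

\begin{proof}
Write $P=P(v)$ and let $p$ be the base point of $v$.

$\bullet$ We first show that $p\in P^\circ$ and $T_pP=W(v)$. Let $u(\cdot)$ be a
smooth local section of $W$. Its horizontal lift is a vector field on the set of
regular vectors. Along an integral curve $v_s$, the variation field of the lines
$\gamma_{v_s}$ is parallel, so these lines are at bounded distance from each
other. Hence the tangent cone of $P$ at $p$ contains $W(v)$, and is equal to it.

$\bullet$ The curvature of $P$ vanishes at $p$. Indeed, for $w\in T_pP$ close to
$v$, the segment $\gamma_w([-T,T])$ lies in the totally geodesic submanifold
$P^\circ$. So $W_T(w)$ is the sum of a subspace tangent to $P$ and a subspace
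normal to $P$. It is close to $W_T(v)=T_pP$, hence equal to $T_pP$. We get
$R(u,w)w=0$ for all $u\in T_pP$ and all $w\in T_pP$ near $v$, hence for all
$u,w\in T_pP$.

$\bullet$ It remains to prove that all the lines parallel to $\gamma_v$ are
regular. By the first two steps, $P$ will then be closed, flat and without
boundary. Assume the contrary. There is a flat strip
$(t,r)\mapsto\exp(tv+ru)$, $t\in\R$, $r\in[0,1]$, whose lines $\ell_r$ are
regular for $r<1$, whereas $\ell_1$ is not. Since $\ell_1$ ends in $U$, its rank
is larger than $k$. The normal bundle of $P$ along the lines $\ell_r$, $r<1$,
extends to a parallel bundle $N$ of rank $m$ on the closed strip. It is
invariant under $R(\cdot,b)b$ for $b$ tangent to the strip. There is a nonzero
parallel Jacobi field along $\ell_1$ with values in $N$.

Extend $u$ to a local section $u(\cdot)$ of $W$. Let $J_0$ be a Jacobi field
along $\ell_0$ with values in $N$, given by a variation $v_s$ of $v$. Set
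$$
Y(t,r)=\partial_s|_{s=0}\exp\bigl(tv_s+r\,u(v_s)\bigr).
$$
Fix $r_0<1$. For small $s$, the parallel transport of $v_s$ along
$\exp(r\,u(v_s))$, $0\le r\le r_0$, remains regular. By the first step, this
geodesic cannot leave $P(v_s)$. So we are varying the strip $\R\times[0,r_0]$
among affinely parametrized flat strips. It follows that $Y$ is a Jacobi field
along every segment of the closed strip, and so is its component $J$ in $N$.

The field $J$ depends linearly on $J_0$ and extends it, so we have built a space
of such fields of dimension $2m$. The restriction to $\ell_1$ maps it to the
space of Jacobi fields with values in $N$, which has the same dimension. This
map has a kernel or is onto. In both cases, some $J\ne0$ is bounded on $\ell_1$.
Since $|J|$ is convex on the strip, $J_0$ is bounded, hence parallel. This is
absurd, because $J_0$ is nonzero and normal to $W(v)$.
\end{proof}

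We call $F(v)=P(v)$ a \emph{regular flat}. If $m=0$, then $X$ is Euclidean and
(a) holds. We assume from now on that $m\ge1$.

\subsection{Jacobi fields along a flat}

Let $F$ be a regular flat. We identify it with $\R^k$, and the letters $a,b$
stand for constant vector fields on $F$. Let $E=E(F)$ be the space of smooth
vector fields along $F$ that are normal to $F$ and satisfy the Jacobi equation
along every line of $F$. For $J\in E$, the function $|J|$ is convex on $F$.
Therefore the space
$$
K_a=\{J\in E\mid \nabla_aJ=0\ \mbox{on}\ F\}
$$
is also the space of the $J\in E$ that are bounded on one line of direction $a$.

\begin{lem}\label{E}
The restriction to a regular line of $F$ is an isomorphism from $E$ to the space
of Jacobi fields along this line that are normal to $F$. Thus $\dim E=2m$, and
the values of $E$ at any point fill the normal space of $F$. Moreover,
\begin{equation}\label{system}
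\nabla_b\nabla_aJ=-R(J,b)a\qquad(J\in E).
\end{equation}
\end{lem}

\begin{proof}
If $J$ vanishes on a regular line, then it is a parallel Jacobi field along all
the parallel lines. These are regular, so $J=0$. Conversely, a Jacobi field
along a regular line comes from a variation $v_s$ through regular vectors. The
flats $F(v_s)$ have isometric parametrizations $\phi_s$ that are smooth in $s$.
The normal part $J$ of $Y=\partial_s\phi_s$ belongs to $E$, which gives
surjectivity. Since $\nabla_b\partial_a\phi_s=0$ for all $s$, we have
$\nabla_b\nabla_aY=R(b,Y)a$, and (\ref{system}) follows.
\end{proof}

We can now parametrize the flats near $F$. There are a neighbourhood $\Sigma$ of
$0$ in $\R^{2m}$, regular unit vectors $w_\sigma$ and isometries
$$
\phi_\sigma:\R^k\to F_\sigma=F(w_\sigma),
$$
all smooth in $\sigma\in\Sigma$, with the following properties: $F_0=F$, the
vector $w_\sigma$ is based at $\phi_\sigma(0)$, and the normal part of the
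variation of $\phi_\sigma$ gives an isomorphism $T_\sigma\Sigma\to E(F_\sigma)$.
We define
$$
\Psi:\Sigma\times\R^k\times\R^k\to TX,\qquad
\Psi(\sigma,a,x)=d_x\phi_\sigma(a).
$$
The variation of $\phi_\sigma$ in the direction $\dot\sigma$ is $J+\kappa$,
where $J\in E(F_\sigma)$ and $\kappa$ is a Killing field of $\R^k$. The
horizontal and vertical components of $d\Psi(\dot\sigma,\dot a,\dot x)$ are
\begin{equation}\label{dPsi}
J(x)+\kappa(x)+\dot x\qquad\mbox{and}\qquad\nabla_aJ(x)+\tau,
\qquad\mbox{where}\quad\tau=\nabla_a\kappa+\dot a .
\end{equation}
The vector $\tau\in\R^k$ does not depend on $x$. We call it the \emph{tilt} of
$(\dot\sigma,\dot a)$. By (\ref{dPsi}) and lemma \ref{E}, $\Psi$ is a local
diffeomorphism near any point whose image is regular.

\subsection{Singular directions}

\begin{defin}
A vector $a\ne0$ of $F$ is a \emph{singular direction} if some line of $F$ with
direction $a$ carries a nonzero parallel Jacobi field normal to $F$.
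\end{defin}

For $J,I\in E$, consider the Wronskian
$$
\omega_{x,a}(J,I)=\langle\nabla_aJ,I\rangle(x)-\langle J,\nabla_aI\rangle(x).
$$
It is constant along the line $x+\R a$. In other words, it is a Killing $1$-form
on $\R^k$, so it is \emph{affine in $x$} and linear in $a$. If the restriction
of $E$ to $x+\R a$ is injective, then it is onto the Jacobi fields normal to
$F$, and $\omega_{x,a}$ is nondegenerate. Otherwise some nonzero element of $E$
vanishes on this line; it lies in $K_a$ and in the kernel of $\omega_{x,a}$.

\begin{lem}\label{singular}
For $a\ne0$, the following are equivalent:
\begin{enumerate}
\item $a$ is a singular direction;
\item $K_a\ne0$;
\item $\omega_{x,a}$ is degenerate for some $x$;
\item $\omega_{x,a}$ is degenerate for every $x$.
\end{enumerate}
\end{lem}

\begin{proof}
The implications $4\Rightarrow3\Rightarrow2\Rightarrow1$ are clear. The
restriction of $E$ to a line has a kernel or is onto, whence $1\Rightarrow2$.

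Assume that 4 fails. The determinant of $\omega_{x,a}$ is a polynomial in $x$,
so the set $G$ where it does not vanish is dense in $F$. Let $J\in K_a$. We have
to prove that $J=0$.

By (\ref{system}), $R(J,b)a=0$ for all $b$. We claim that $R(J,a)b=0$ as well.
For $u=b+sJ$, we have $R(u,a)a=0$. The operator $R(\cdot,u)u$ is semidefinite
and $\langle R(a,u)u,a\rangle=0$, so $R(a,u)u=0$. The coefficient of $s$ gives
$R(a,b)J+R(a,J)b=0$. The Bianchi identity gives $R(a,b)J=R(a,J)b$, and the claim
follows.

Let $I\in E$ and $e=\nabla_bJ$. The function
$\langle J,\nabla_aI\rangle=-\omega_{x,a}(J,I)$ is affine. Its derivative in the
direction $b$ is $\langle e,\nabla_aI\rangle$, because
$$
\langle J,\nabla_b\nabla_aI\rangle=-\langle R(I,b)a,J\rangle
=-\langle R(J,a)b,I\rangle=0.
$$
So $\langle e,\nabla_aI\rangle$ is constant on $F$. We differentiate it once
more.

In the direction $a$, using $\nabla_ae=-R(J,a)b=0$, we get
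$\langle e,R(I,a)a\rangle=0$ for all $I$. Hence $R(e,a)a=0$, and $e$ is a
parallel Jacobi field along the lines of direction $a$.

In the direction $b$, we get
$$
\langle R(J,b)b,\nabla_aI\rangle+\langle e,R(I,b)a\rangle=0.
$$
At a point $x\in G$, we can take $I(x)=0$ and $\nabla_aI(x)$ any normal vector.
Thus $R(J,b)b=0$ on $G$, and this holds for every $J\in K_a$. Along $x+\R a$,
the field $e$ agrees with an element of $K_a$, since the restriction of $E$ is
onto. So $R(e,b)b=0$ on $G$ too. By density, both identities hold on $F$.

Now let $b$ be the direction of a regular line. We have
$\nabla_be=-R(J,b)b=0$, so $e$ is a parallel Jacobi field along the lines of
direction $b$, and $e=0$. Then $J$ is itself parallel along these lines, and
$J=0$.
\end{proof}

Proposition \ref{key} follows from propositions \ref{caseb} and \ref{casea}
below, according to whether some $F_\sigma$ has no singular direction or all of
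them have one.

\section{Flats without singular direction}\label{nosing}

\begin{prop}\label{caseb}
If some flat $F_\sigma$ has no singular direction, then (b) holds.
\end{prop}

We may assume that this flat is $F_0$. By lemma \ref{singular}, the assumption
means that $\det\omega_{0,a}\ne0$ for all unit vectors $a$, which is an open
condition. We shrink $\Sigma$ so that it holds for every $\sigma$. Then
$F_\sigma$ is the parallel set of each of its lines.

\begin{lem}\label{long}
After shrinking $\Sigma$ around $0$, there is $\varepsilon>0$ such that
$\partial F_\sigma\cap\partial F_{\sigma'}$ has Tits diameter at most
$\pi-\varepsilon$ whenever $\sigma\ne\sigma'$.
\end{lem}

\begin{proof}
Otherwise there are $\sigma_j\ne\sigma'_j$ tending to $0$, and unit vectors
$a_j\to a$, $a'_j\to-a$ of $F_{\sigma_j}$ that point to $\partial F_{\sigma'_j}$.
The function
$$
f_j(x)=\frac{d(\phi_{\sigma_j}(x),F_{\sigma'_j})}{|\sigma_j-\sigma'_j|}
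$$
is convex on $\R^k$, and nonincreasing in the directions $a_j$ and $a'_j$. Up to
a subsequence, $(\sigma_j-\sigma'_j)/|\sigma_j-\sigma'_j|$ converges to a unit
vector, which corresponds to a nonzero $J\in E(F_0)$. Then $f_j$ converges to
$|J|$ uniformly on compact sets. So $|J|$ is constant in the direction $a$, and
$K_a\ne0$. This contradicts lemma \ref{singular}.
\end{proof}

Let $\xi_\sigma(a)\in\partial F_\sigma$ be the point in the direction $a$.
Consider the continuous map
$$
\Theta:\Sigma\times S^{k-1}\times S^{k-1}\to\partial X\times\partial X,\qquad
\Theta(\sigma,a,a')=(\xi_\sigma(a),\xi_\sigma(a')).
$$
Both sides are manifolds of dimension $2m+2(k-1)=2(n-1)$. By lemma \ref{long},
$\Theta$ is injective on the set $\{\angle(a,a')>\pi-\varepsilon\}$. By
invariance of domain, the image $\mathcal O$ of this set is open.

\begin{lem}\label{onepoint}
If $\sigma\ne\sigma'$, then $\partial F_\sigma$ and $\partial F_{\sigma'}$ have
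at most one common point.
\end{lem}

\begin{proof}
Two common points would be at distance less than $\pi$. The Tits geodesic
between them is unique, so it lies in both spheres. Extend it to great circles
$c\subset\partial F_\sigma$ and $c'\subset\partial F_{\sigma'}$, parametrized by
arclength. By lemma \ref{long}, they do not agree on an interval of length
$\pi$. So we can choose the origin in such a way that $c=c'$ on some interval
$[-\alpha,0]$, $\alpha>0$, and $c(\delta)\ne c'(\delta)$ for arbitrarily small
$\delta>0$.

The pair $(c(-\pi),c(0))$ lies in $\mathcal O$. For such a $\delta$, small enough
and less than $\varepsilon$, we can therefore write
$$
(c(\delta-\pi),c'(\delta))=\Theta(\sigma'',a,a').
$$
The path that follows $c$ on $[\delta-\pi,0]$ and then $c'$ on $[0,\delta]$ is a
local geodesic of length $\pi$, so it is minimizing. Hence $a'=-a$, and the two
points are the ends of a line of $F_{\sigma''}$. The parallel set of this line
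is $F_{\sigma''}$, so $c(0)\in\partial F_{\sigma''}$ by (\ref{halfplane}).

The spheres $\partial F_\sigma$ and $\partial F_{\sigma''}$ now share the points
$c(\delta-\pi)$ and $c(0)$, at distance $\pi-\delta$. Lemma \ref{long} gives
$\sigma''=\sigma$. Then $c'(\delta)$ is the antipode of $c(\delta-\pi)$ in
$\partial F_\sigma$, that is $c(\delta)$, a contradiction.
\end{proof}

We can now prove proposition \ref{caseb}.

\begin{proof}
By lemma \ref{onepoint}, $\Theta$ is injective on the set $\{a\ne a'\}$. It is
thus a homeomorphism from this set to an open subset of
$\partial X\times\partial X$. On that open subset the Tits distance is
continuous, because $\Td\circ\Theta=\angle(a,a')$.

In particular, the union of the spheres $\partial F_\sigma$ is open. It contains
the point $w_0^+\in U$. Let $\xi\in\partial F_\sigma$ and $\xi_j\to\xi$. For
small $\delta>0$, choose $\zeta\in\partial F_\sigma$ with
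$\Td(\xi,\zeta)=\delta$. Then $\Td(\xi_j,\zeta)\to\delta$, so that
$\limsup\Td(\xi_j,\xi)\le2\delta$. As $\delta$ is arbitrary, (b) holds on a small
connected neighbourhood of $w_0^+$.
\end{proof}

\section{Flats with singular directions}\label{sing}

This section proves the following result.

\begin{prop}\label{casea}
If every flat $F_\sigma$ has a singular direction, then (a) holds.
\end{prop}

We show that the singular directions form a submanifold of $TX$ that is tangent
to the horizontal distribution.

\subsection{A smooth family of singular directions}

The set $S_\sigma\subset\R^k\setminus\{0\}$ of singular directions of $F_\sigma$
is the zero set of $Q_\sigma(a)=\det\omega_{0,a}$. This is a nonzero homogeneous
polynomial of degree $2m$, whose coefficients are smooth in $\sigma$. Let
$$
\ZZ=\{(\sigma,a)\mid a\in S_\sigma\}.
$$

\begin{lem}
Near one of its points, $\ZZ$ is a smooth submanifold of $\Sigma\times\R^k$ on
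which the projection to $\Sigma$ is a submersion.
\end{lem}

\begin{proof}
The set of pairs $(Q,a)$, where $Q$ is homogeneous of degree $2m$, $a\ne0$ and
$Q(a)=0$, is semialgebraic. This set and the space of polynomials have finite
partitions into smooth submanifolds, such that each piece of the first projects
submersively onto a piece of the second (\cite{BCR}, chapter 9).

In a finite partition of a nonempty topological space into locally closed sets,
one of the sets has nonempty interior. So $Q_\sigma$ stays in a single piece for
$\sigma$ in some nonempty open set. Over this open set, $\ZZ$ is nonempty and is
a finite disjoint union of submanifolds that project submersively. One of them
has nonempty interior in $\ZZ$.
\end{proof}

From now on, $\ZZ$ denotes a small open piece of this submanifold. At a point
$(\sigma,a)\in\ZZ$, we write $F=F_\sigma$, $E=E(F)$ and $H=T_aS_\sigma$. The
space $H$ contains $a$, and has dimension $k-r$ with $r\ge1$, since
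$Q_\sigma\ne0$.

Every $J\in E$ comes from a tangent vector $(\dot\sigma,\dot a)$ to $\ZZ$, and
$\dot a$ is determined modulo $H$. The tilt therefore defines a linear map
$$
\TT:E\to\R^k/H .
$$
Let $K^0=K_a\cap\ker\TT$. It is defined by linear conditions that depend
smoothly on $(\sigma,a)$. We shrink $\ZZ$ around a point where its dimension is
minimal, so that $K^0$ is a smooth vector bundle.

\begin{lem}\label{count}
The space $K^0$ is not zero.
\end{lem}

\begin{proof}
It is enough to show that $\dim K_a>r$. By lemma \ref{singular}, for every
$x\in F$, some nonzero element of $K_a$ vanishes at $x$. On an open set where
the space of these elements has constant dimension, we choose one of them,
$J_x$, smoothly in $x$. Let $J'_b\in K_a$ be the derivative of $x\mapsto J_x$ in
the direction $b$ at a given point $x$. Differentiating $J_x(x)=0$, we get
$$
J'_b(x)+(\nabla_bJ_x)(x)=0.
$$
So the kernel of the linear map $b\mapsto J'_b\in K_a/\R J_x$ is contained in
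$$
D=\{b\mid(\nabla_bJ_x)(x)=0\}.
$$
For $b\in D\setminus\{0\}$, the field $J_x$ vanishes on $x+\R b$, so
$b\in S_\sigma$. As $D$ is a vector space containing $a$, we have $D\subset H$.
The rank of our linear map is thus at least $r$, and $\dim K_a\ge r+1$.
\end{proof}

\subsection{The parallel set of a singular line}

Let $P$ be the parallel set of the lines of $F$ with direction $a$, and $d$ its
dimension.

\begin{lem}\label{parallel}
We have $F\subset P^\circ$ and $d>k$. The space $K^0$ is the space $E^\top$ of
the elements of $E$ that are tangent to $P$. Near any point of $F$, the
submanifold $P$ and its direction field depend smoothly on $(\sigma,a)$.
\end{lem}

\begin{proof}
$\bullet$ An element of $K^0$ comes from a unique tangent vector to $\ZZ$ with
zero tilt. A section of $K^0$ thus defines a vector field on $\ZZ$. Let
$(\sigma(s),a(s))$ be an integral curve. By (\ref{dPsi}), the variation field of
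the lines $t\mapsto\phi_{\sigma(s)}(x+ta(s))$ is parallel. So these lines are
parallel to each other, and $F_{\sigma(s)}\subset P$. It follows that for all
$J\in K^0$ and $x\in F$, the vector $J(x)$ is in the tangent cone of $P$. By
lemma \ref{count}, $d>k$.

$\bullet$ Conversely, choose two points $x,z$ on a regular line of $F$, so far
apart that the parallel Jacobi fields along $[x,z]$ are tangent to $F$. Let
$x_s$ and $z_s$, $s\ge0$, be two geodesics of $P$ issued from $x$ and $z$. Since
$\Psi$ is a local diffeomorphism at regular vectors, the segment $[x_s,z_s]$
lies in a flat $F_{\sigma(s)}$ for small $s$, with $\sigma(s)$ smooth. By
semicontinuity of the dimension, the parallel Jacobi fields along $[x_s,z_s]$
are tangent to $F_{\sigma(s)}$.

This applies to the direction field of $P$, which thus defines a direction
$a(s)$ of $F_{\sigma(s)}$. The lines with this direction have $P$ as parallel
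set, and $d>k$, so $a(s)$ is singular. We get a smooth curve $(\sigma(s),a(s))$
in $\ZZ$, along which the lines remain parallel. Their variation field is
bounded. So the velocity of this curve at $s=0$ has zero tilt and defines an
element $J$ of $K^0$. The vectors $J(x)$ and $J(z)$ are the components normal to
$F$ of the initial velocities of $x_s$ and $z_s$.

$\bullet$ The tangent cone of $P$ at $x$ is therefore the vector space
$T_xF+\{J(x)\mid J\in K^0\}$. So $x\in P^\circ$. Every point of $F$ lies on an
open segment of $F$ issued from $x$, hence $F\subset P^\circ$.

As $P^\circ$ is totally geodesic, we have a splitting
$$
E=E^\top\oplus E^\perp
$$
into fields tangent and normal to $P$. By lemma \ref{E}, these spaces have
dimensions $2(d-k)$ and $2(n-d)$. The first step gives $K^0\subset E^\top$. An
element of $E$ is determined by its values at $x$ and $z$, so the second step
gives equality. In particular, $d$ is constant on $\ZZ$.

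Finally, given a point of $F$, choose $d-k$ sections of $K^0$ whose values at
this point form a basis of the normal space of $F$ in $P$. Composing their flows
and applying $\Psi$, we get a local parametrization of $P$ and of its direction
field, which is smooth in $(\sigma,a)$.
\end{proof}

\begin{lem}\label{notilt}
The map $\TT$ is zero, and $H\setminus\{0\}\subset S_\sigma$. The restriction to
a line $\ell$ of $F$ with direction $a$ is an isomorphism from $E^\perp$ to the
space of Jacobi fields along $\ell$ that are normal to $P$. The parallel Jacobi
fields along $\ell$ are the parallel fields tangent to $P$.
\end{lem}

\begin{proof}
Take a curve in $\ZZ$ through $(\sigma,a)$, whose velocity defines $J\in E$ and
has tilt $\tau$. Let $P_s$ be the corresponding parallel sets and $a_s$ their
direction fields. Parametrize $P_s$ smoothly near a point of $F$, with variation
field $Y$. Let $b$ be the component of $\nabla_sa_s|_{s=0}$ tangent to $P$.
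Since $a_0$ is parallel on $P$, the field $b$ does not depend on the
parametrization. It is thus defined on a neighbourhood of $F$ in $P$.

For $y,z$ tangent to $P$, we have $\nabla_ya_s=0$ and $R(a_0,z)y=0$. As $P$ is
totally geodesic,
$$
\langle\nabla_yb,z\rangle=\langle\nabla_y\nabla_sa_s,z\rangle
=\langle R(y,Y)a_0,z\rangle=\langle R(a_0,z)y,Y\rangle=0 .
$$
So $b$ is a parallel vector field on $P$ near $F$. It is then a parallel Jacobi
field along the regular lines of $F$, hence is tangent to $F$ at the points of
$F$. By (\ref{dPsi}), $b=\tau$ on $F$.

For any $t\in\R$, the field $c=a_0+tb$ is parallel on $P$ near $F$, so
$R(y,c)c=0$ for all $y$ tangent to $P$. As $d>k$, the vector $a+t\tau$ is a
singular direction of $F$, or is zero. Therefore $\tau\in H$, which proves that
$\TT=0$. For curves with constant $\sigma$, the tilt is an arbitrary element of
$H$. So the nonzero vectors of $a+H=H$ are singular.

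We now have $K_a=K^0=E^\top$. No nonzero element of $E^\perp$ is therefore
bounded on $\ell$. The restriction of $E^\perp$ to $\ell$ is injective, it is
onto by comparison of dimensions, and its image contains no nonzero parallel
field. On the other hand, parallel fields tangent to $P$ are Jacobi fields along
$\ell$.
\end{proof}

\subsection{Reduction of the holonomy}

We can now prove proposition \ref{casea}.

\begin{proof}
Restrict $\Psi$ to $\ZZ\times\R^k$. In formula (\ref{dPsi}), the quantities
$J\in E$, $\tau\in H$ and $\dot x\in\R^k$ are then arbitrary and independent,
because $\TT=0$. By lemmas \ref{parallel} and \ref{notilt}, the image of $d\Psi$
is the sum of the whole horizontal space and of the vertical space
$TP^\perp\oplus H$. The latter has constant dimension
$$
(n-d)+(k-r)\le n-2 .
$$
So $\Psi$ has constant rank. It maps a small neighbourhood of any point onto a
submanifold of $TX$, which we call a \emph{sheet}. Sheets are tangent to the
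horizontal distribution.

Fix $(\sigma,a)\in\ZZ$, and let $p=\phi_\sigma(0)$ and $v=\Psi(\sigma,a,0)$. Let
$Z$ be the intersection of $T_pX$ with the sheet of $(\sigma,a,0)$. It is a
submanifold, and $T_vZ=T_pP^\perp\oplus H$. We view endomorphisms of $T_pX$ as
linear vector fields. Let $\hh$ be the Lie algebra of the skew-symmetric
endomorphisms that are tangent to $Z$ in a neighbourhood of $v$. Since
$\hh v\subset T_vZ$, we have
\begin{equation}\label{small}
\dim\hh v\le n-2 .
\end{equation}

$\bullet$ For $y\in X$, let $\mathcal R_y$ be the set of endomorphisms of $T_pX$
obtained by parallel transport along $[y,p]$ of the curvature endomorphisms
$R(y_1,y_2)$, $y_1,y_2\in T_yX$. Let $(\sigma',a',x')\in\ZZ\times\R^k$ be close
to $(\sigma,a,0)$, with $\phi_{\sigma'}(x')=p$, and let
$v'=\Psi(\sigma',a',x')\in Z$. We claim that for all $y\in F_{\sigma'}$, the
elements of $\mathcal R_y$ are tangent to $Z$ near $v'$.

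Indeed, up to sign, the curvature is the vertical part of the bracket of
horizontal vector fields, so it is tangent to the sheets. The path
$x\mapsto\Psi(\sigma',a',x)$ over the segment $[p,y]$ is horizontal. It is
covered by finitely many sheets, each of which is locally invariant under
horizontal flows. Parallel transport along $[p,y]$ thus maps the germ of $Z$ at
$v'$ to the fibre over $y$ of the last sheet. This proves the claim.

$\bullet$ We show that $Z$ is real analytic near $v$. By the claim,
$\mathcal R_y\subset\hh$ for $y\in\gamma_v$. So $\hh v$ contains the images of
all the operators $R(\cdot,\dot\gamma_v)\dot\gamma_v$, transported to $p$. These
images span $W(v)^\perp$, which is $T_pP^\perp$ by lemma \ref{notilt}. By the
same lemma, $Z$ contains a neighbourhood of $v$ in $H$. The analytic map
$$
\hh\times H\to T_pX,\qquad(A,u)\mapsto e^Au
$$
is therefore a submersion from a neighbourhood of $(0,v)$ onto a neighbourhood
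of $v$ in $Z$. So $v$ has a connected neighbourhood $Z'$ in $Z$ which is an
analytic submanifold of $T_pX$. A skew-symmetric endomorphism that is tangent to
$Z'$ on a nonempty open subset is tangent to it everywhere, and belongs to
$\hh$.

$\bullet$ Let $w'\in T_pX$ be a unit vector close to the regular vector
$w_\sigma$. It is tangent to a flat $F_{\sigma'}$, and $p=\phi_{\sigma'}(x')$
with $(\sigma',x')$ close to $(\sigma,0)$. As $\ZZ\to\Sigma$ is a submersion, we
can find $a'$ close to $a$ with $(\sigma',a')\in\ZZ$, and then
$\Psi(\sigma',a',x')\in Z'$. The two previous steps show that
$\mathcal R_y\subset\hh$ for all $y\in\gamma_{w'}$.

There is thus a connected open neighbourhood $V\subset U$ of $w_\sigma^+$ such
that $\mathcal R_y\subset\hh$ for all $y\in C(p,V)$. Trivialize $TX$ by parallel
transport along the rays issued from $p$. In this trivialization, the connection
form at $y$ is an integral of elements of $\mathcal R_z$, $z\in[p,y]$. On
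$C(p,V)$, it takes its values in $\hh$. So the holonomy Lie algebra of this cone
is contained in $\hh$, and it has small holonomy by (\ref{small}).
\end{proof}

\section{Rank rigidity}\label{end}

\subsection{Limit sets}

We prove theorem \ref{local}. Theorem \ref{full} is the case $U=\partial X$.

\begin{proof}
Let $V\subset U$ be given by proposition \ref{key}, and let $\xi\in V$. There
are isometries $g_j$ of $X$ such that $g_jq\to\xi$ for all $q\in X$.

Assume first that (a) holds. For every $\rho>0$, the ball $B(g_jp,\rho)$ is
contained in $C(p,V)$ when $j$ is large. It is isometric to $B(p,\rho)$, so the
latter has small holonomy. The holonomy Lie algebra of $X$ at $p$ is the
increasing union of those of the balls $B(p,\rho)$, hence is equal to one of
them. So $X$ has small holonomy, and the conclusion follows.

Assume now that (b) holds. Up to a subsequence, $g_j^{-1}q$ converges to a point
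$\eta\in\partial X$, which does not depend on $q$. Consider the line from $\eta$
through a point $q$, and let $\zeta$ be its other end. We have
$$
\angle_{g_jq}(q,g_j\zeta)=\angle_q(g_j^{-1}q,\zeta)\longrightarrow\pi .
$$
In the triangle with vertices $q$, $g_jq$ and $g_j\zeta$, the sum of the angles
at $q$ and $g_jq$ is at most $\pi$. So $\angle_q(g_jq,g_j\zeta)\to0$, and
$g_j\zeta\to\xi$. By (b), this convergence holds in the Tits metric. If $\zeta'$
is the end of another line issued from $\eta$, we get
$$
\Td(\zeta,\zeta')=\Td(g_j\zeta,g_j\zeta')\longrightarrow0 .
$$
All the lines issued from $\eta$ are therefore parallel. They cover $X$, so $X$
is a parallel set and splits off a factor $\R$.
\end{proof}

\subsection{Analytic and Einstein metrics}

We now prove theorem \ref{analytic}.

\begin{proof}
Einstein metrics are real analytic \cite{DK}. On a simply connected analytic
manifold, all connected open subsets have the same holonomy Lie algebra
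(\cite{KN}, section II.10). We apply proposition \ref{key} with $U=\partial X$.
If (a) holds, then $X$ has small holonomy and we are done.

Assume that (b) holds. The two topologies of $\partial X$ then agree on $V$,
which is open for both. This is excluded in the first case of the theorem.

In the second case, write $\mathrm{Ric}=-c$. If $c=0$, then $X$ is Euclidean, so
let $c>0$. The sectional curvature is at least $-c$. Choose a compact set
$K\subset V$ with nonempty interior and a point $p\in X$. We estimate the volume
$v(\rho)$ of $C(p,K)\cap B(p,\rho)$ in two ways.

The set $K$ is compact for the Tits metric. Given $\varepsilon>0$, the truncated
cone is thus covered by $N_\varepsilon$ balls of radius $2\varepsilon\rho$, with
$N_\varepsilon$ independent of $\rho$. By volume comparison,
$v(\rho)\le CN_\varepsilon e^{C\varepsilon\rho}$, where $C$ depends only on $n$
and $c$.

On the other hand, let $A\ge0$ be the shape operator of the spheres centred at
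$p$, and $h=\mathrm{tr}\,A$. Along a ray, the Riccati equation gives
$h'=c-\mathrm{tr}\,A^2\ge c-h^2$. Since $h$ tends to $+\infty$ at $p$, we get
$h\ge\sqrt c$. So $v(\rho)$ grows at least like $e^{\sqrt c\,\rho}$. This is a
contradiction for small $\varepsilon$.
\end{proof}

\subsection{Flats without singular direction, revisited}

The situation of section \ref{nosing} is very constrained: near $\partial F$,
the Tits boundary is a manifold in which the boundaries of the nearby flats meet
like the lines of a projective space. We have excluded it only with the help of
the assumptions of our theorems.

\begin{question}\rm
Let $F$ be a regular flat of dimension $k$, with $2\le k<n$. Does $F$ always
contain a singular direction?
\end{question}

A positive answer would remove alternative (b) from proposition \ref{key}. Rank
rigidity would then hold for all analytic Hadamard manifolds.

\begin{thebibliography}{BCR}

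\bibitem[Ba1]{Ba1} W. Ballmann, \emph{Nonpositively curved manifolds of higher
rank}, Ann. of Math. 122 (1985), 597--609.

\bibitem[Ba2]{Ba2} W. Ballmann, \emph{Lectures on spaces of nonpositive
curvature}, DMV Seminar 25, Birkh\"auser, 1995.

\bibitem[BBr]{BBr} W. Ballmann, M. Brin, \emph{Rank rigidity of Euclidean
polyhedra}, Amer. J. Math. 122 (2000), 873--885.

\bibitem[BBE]{BBE} W. Ballmann, M. Brin, P. Eberlein, \emph{Structure of
manifolds of nonpositive curvature I}, Ann. of Math. 122 (1985), 171--203.

\bibitem[BBS]{BBS} W. Ballmann, M. Brin, R. Spatzier, \emph{Structure of
manifolds of nonpositive curvature II}, Ann. of Math. 122 (1985), 205--235.

\bibitem[BBu]{BBu} W. Ballmann, S. Buyalo, \emph{Periodic rank one geodesics in
Hadamard spaces}, Contemp. Math. 469 (2008), 19--27.

\bibitem[BCR]{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real algebraic
geometry}, Springer, 1998.

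\bibitem[BH]{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive
curvature}, Springer, 1999.

\bibitem[BS]{BS} K. Burns, R. Spatzier, \emph{Manifolds of nonpositive curvature
and their buildings}, Publ. Math. IH\'ES 65 (1987), 35--59.

\bibitem[CaS]{CaS} P.-E. Caprace, M. Sageev, \emph{Rank rigidity for CAT(0) cube
complexes}, Geom. Funct. Anal. 21 (2011), 851--891.

\bibitem[CG]{CG} J. Cheeger, D. Gromoll, \emph{On the structure of complete
manifolds of nonnegative curvature}, Ann. of Math. 96 (1972), 413--443.

\bibitem[CS]{CS} Y. Coud\`ene, B. Schapira, \emph{Generic measures for geodesic
flows on nonpositively curved manifolds}, J. \'Ec. polytech. Math. 1 (2014),
387--408.

\bibitem[DK]{DK} D. DeTurck, J. Kazdan, \emph{Some regularity theorems in
Riemannian geometry}, Ann. Sci. \'Ec. Norm. Sup. 14 (1981), 249--260.

\bibitem[EH]{EH} P. Eberlein, J. Heber, \emph{A differential geometric
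characterization of symmetric spaces of higher rank}, Publ. Math. IH\'ES 71
(1990), 33--44.

\bibitem[EO]{EO} J.-H. Eschenburg, C. Olmos, \emph{Rank and symmetry of
Riemannian manifolds}, Comment. Math. Helv. 69 (1994), 483--499.

\bibitem[Fe]{Fe} D. Ferus, \emph{On the completeness of nullity foliations},
Michigan Math. J. 18 (1971), 61--64.

\bibitem[He]{He} J. Heber, \emph{On the geometric rank of homogeneous spaces of
nonpositive curvature}, Invent. Math. 112 (1993), 151--170.

\bibitem[KN]{KN} S. Kobayashi, K. Nomizu, \emph{Foundations of differential
geometry I}, Interscience, 1963.

\bibitem[Si]{Si} J. Simons, \emph{On the transitivity of holonomy systems}, Ann.
of Math. 76 (1962), 213--234.

\bibitem[St1]{St1} S. Stadler, \emph{CAT(0) spaces of higher rank I},
arXiv:2212.07082.

\bibitem[St2]{St2} S. Stadler, \emph{CAT(0) spaces of higher rank II},
arXiv:2212.07092.

\end{thebibliography}

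\end{document}
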